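# Constant-Factor Link Scheduling and Weighted Sum-Rate Maximization in Metric Interference Networks by SINR Duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $n$ wireless links in a metric space, with path loss exponent $\alpha$ and power control. Three problems are treated: serving all links in the fewest slots, selecting a feasible set of maximum weight, and maximizing the weighted sum-rate. The best known approximation ratios for them grow with the instance, even in the plane. We give polynomial-time algorithms whose ratios depend on $\alpha$ alone, for every metric, every $\alpha>0$, and link-dependent SINR targets of at least one. The duality of forward and reverse links is used twice. First, we show that a metric network is equivalent, up to a constant, to the geometric mean of itself and its reverse, which is a symmetric network. Second, reverse-link powers serve as prices in a polite partition rule that turns the solution of a linear program into a schedule.

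## I. Introduction

### A. System Setup and Problem Statement

We work in the physical model of wireless networks [2]. Each link has a transmitter and a receiver in a metric space, and received power decays as distance to the power $-\alpha$. Interference is treated as noise. A set of links is feasible if some choice of powers gives every link its target signal-to-interference-plus-noise ratio (SINR). The total power in a slot may be limited or unlimited.

The link scheduling problem (**LSP**) asks for a partition of the links into the fewest feasible sets. The maximum weight set problem (**MWSP**) asks for a heaviest feasible set. It is the problem solved in each slot by a queue-based scheduler. In the weighted sum-rate maximization problem (**WSRMP**), the SINRs are chosen too. We ask whether these problems can be approximated within a constant factor.

### B. Related Works

Worst-case scheduling with power control was introduced in [3]. Finding a largest feasible set is NP-hard in the plane [4], and **WSRMP** is NP-hard for general gains [5]. Early bounds for **LSP** depended on both $n$ and the ratio $\Delta$ of the longest to the shortest link [6].

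Kesselheim found a constant-factor algorithm for the *unweighted* selection problem [7] and extended it to all metrics and link-dependent targets [8]. This gives $O(\log n)$ ratios for scheduling, for weights, and for flexible rates.

Better ratios are known in *fading metrics*, where $\alpha$ exceeds the doubling dimension. Halldórsson and Tonoyan obtained $O(\log^*\Delta)$ for **LSP** and **MWSP** with a common target [9]. They also showed that conflict graphs defined by a pairwise rule cannot do better. With link-dependent targets or rate control, the ratio is $O(\log\log\Delta)$, where $\Delta$ now takes the targets into account [10]. To our knowledge, these are the best ratios so far. Constant-factor scheduling is a long-standing open problem; see the survey [11].

Our starting point is the work of Liu, Liu, Xiang and Luo [1]. They convert rate constraints to SINR constraints and exploit the duality of forward and reverse links, which goes back to [12], [13]. In their *polite* allocation, a link uses the reverse network to account for the interference it causes. They study continuous optimization with a fixed set of active links, and do not consider scheduling or approximation ratios.

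### C. Contribution

We obtain constant ratios for all three problems in every metric space.

- *Conversion to a Symmetric Network*: Duality shows that the geometric mean of the forward and reverse cross-talk matrices has norm at most one on a feasible set. We prove the converse up to a constant.
- *Coupling between Link Sets*: The interference between two feasible sets can be arbitrarily large. After a constant refinement of the sets, it has bounded norm once one pair per link is removed.
- *Algorithms under SINR Constraints*: A greedy scan solves **MWSP**, and a linear program followed by a polite partition solves **LSP**, each within a constant. The pairs treated as conflicts depend on the whole instance, so the barrier of [9] does not apply.
- *Rate-SINR Conversion*: **WSRMP** reduces to **MWSP** with a constant loss.

Section II formulates the problems and states the main theorem. Section III gives the two duality tools, Section IV presents the algorithms, and Section V concludes. The geometric proofs are in the Appendix.

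## II. System Model and Problem Formulation

### A. Definition of the Feasible Sets

Link $i$ has transmitter $s_i$ and receiver $r_i$ in a space with metric $d_0$. Its length is $\ell_i=d_0(s_i,r_i)>0$. The noise power is one, so

$$\mathrm{SINR}_i=\frac{p_i\ell_i^{-\alpha}}{1+\sum_{j\ne i}p_j\,d_0(s_j,r_i)^{-\alpha}} .$$

Link $i$ has a target $\gamma_i\ge1$. Its *reach* is $\lambda_i=\gamma_i^{1/\alpha}\ell_i\ge\ell_i$. The power budget is $P_T\in(0,\infty]$.

**Definition 1.** A set $F$ is *feasible* if there are powers with $\sum_{i\in F}p_i\le P_T$ and

$$p_i\ge\lambda_i^\alpha\Big(1+\sum_{j\in F\setminus\{i\}}p_j\,d_0(s_j,r_i)^{-\alpha}\Big),\qquad i\in F. \tag{1}$$

In **LSP** and **MWSP** we assume that each link is feasible alone, that is, $\lambda_i^\alpha\le P_T$. We absorb the budget into the geometry by using the metric

$$d=\min\{d_0,\,P_T^{1/\alpha}\},$$

which leaves the link lengths unchanged. Put $a=\alpha/2$. The *cross-talk matrix* $\Psi$ and its *symmetrization* $S$ have zero diagonal and entries

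$$\Psi_{ij}=\Big(\frac{\lambda_i}{d(s_j,r_i)}\Big)^{\alpha},\qquad 
S_{ij}=\sqrt{\Psi_{ij}\Psi_{ji}}=\Big(\frac{\lambda_i\lambda_j}{d(s_j,r_i)\,d(s_i,r_j)}\Big)^{a}.$$

Entries may be infinite. A subscript $F$ denotes a principal submatrix, $\rho(\cdot)$ the spectral radius, and $\|\cdot\|$ the Euclidean or spectral norm.

Order the links by reach, breaking ties by index, and write $i\prec j$ if $i$ comes first. Let $d(x,j)$ be the distance from a point $x$ to the nearer endpoint of $j$. Let $d(i,j)$ be the least distance between an endpoint of $i$ and an endpoint of $j$.

The letter $C$ denotes a quantity at most $c^{1+\alpha}$ for an absolute constant $c$. It may change from line to line.

### B. Problem Formulation

Given weights $w_i>0$, write $w(F)=\sum_{i\in F}w_i$. The problems are:

- **LSP**: minimize $T$ such that the links can be partitioned into $T$ feasible sets.
- **MWSP**: maximize $w(F)$ over feasible sets $F$.
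- **WSRMP**: for $P_T<\infty$, maximize $\sum_iw_i\log(1+\mathrm{SINR}_i)$ subject to $p_i\ge0$ and $\sum_ip_i\le P_T$.

**Theorem 1.** *For every $\alpha>0$, each of **LSP**, **MWSP** and **WSRMP** has a deterministic polynomial-time algorithm with approximation ratio $2^{O(1+\alpha)}$, valid in every metric space.*

Theorem 1 follows from Theorems 4–6. The gains, targets, weights and budget are given as rational numbers. We describe the algorithms in real arithmetic. Rounding the weights to powers of four, and rounding $S$ and the matrix $K$ of Section IV-B upward within a factor two, changes only the constants.

## III. Preliminaries

### A. SINR Duality

Reversing all links transposes the interference matrix. We use duality in the following form, whose last part is known from [14].

**Lemma 1.** *Let $M$ be a nonnegative square matrix.*

1. *If $Mp\le\theta p$ for some $p>0$, then $\rho(M)\le\theta$.*
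2. *If $\rho(M)<\theta$, there are forward and reverse powers $p,q>0$ with $Mp\le\theta p$ and $M^Tq\le\theta q$.*
3. *The matrix with entries $\sqrt{M_{ij}M_{ji}}$ has norm at most $\rho(M)$.*

*Proof.* For 1), the matrix with entries $M_{ij}p_j/p_i$ is similar to $M$ and has row sums at most $\theta$. For 2), take $p=(I-M/\theta)^{-1}\mathbf 1$ and $q=(I-M^T/\theta)^{-1}\mathbf 1$. For 3), the Cauchy–Schwarz inequality gives

$$\sum_j\sqrt{M_{ij}M_{ji}}\,\sqrt{p_jq_j}\le\theta\sqrt{p_iq_i}.$$

Apply 1) to this symmetric matrix and let $\theta\downarrow\rho(M)$. ∎

### B. Polite Partition

If each link moves to the slot where it receives the least interference, the moves may cycle. They stop if a link also pays for the interference it causes, at prices given by the reverse powers. Weighting a partition by a Perron vector is an argument of Ball and Alon, see [15], and was applied to edge-weighted digraphs in [16]. We give a polynomial-time version.

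> **Algorithm P** (Polite partition). The input is an integer $k\ge1$ and a nonnegative matrix $M$ with zero diagonal and row sums at most $L$, where $L>0$.
> 1. Compute the reverse powers $q=(I-M^T/(2L))^{-1}\mathbf 1$. Start from any partition into $k$ classes, which may be empty.
> 2. Define the cost of link $i$ in class $F$ as $\sum_{j\in F}(q_iM_{ij}+q_jM_{ji})$.
> 3. While some link $i$ has cost above $4Lq_i/k$ in its own class, move it to its cheapest class.

**Lemma 2.** *Algorithm P stops within $2nk$ moves. For each resulting class $F$, the row sums of $M_F$ are at most $4L/k$.*

*Proof.* We have $q=\mathbf 1+M^Tq/(2L)$. Hence $q\ge\mathbf 1$ and $M^Tq\le2Lq$. Summing the coordinates gives $\sum_iq_i\le2n$.

The costs of link $i$ over all classes add up to at most $3Lq_i$, so its cheapest class costs at most $3Lq_i/k$. Each move therefore lowers $\sum_F\sum_{i,j\in F}q_iM_{ij}$ by at least $L/k$. This sum lies in $[0,2nL]$. At termination, $q_i\sum_{j\in F}M_{ij}\le4Lq_i/k$ for each $i\in F$. ∎

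## IV. Optimization Algorithms

We first replace feasibility by a norm condition on $S$, and then bound the coupling between a set satisfying this condition and other links. These two results lead to the algorithms below.

| Sec. | Alg. | Purpose |
|---|---|---|
| III-B | P | Subroutine, polite partition |
| IV-C | W | Greedy scan and pruning, for **MWSP** |
| IV-D | L | Linear program and Algorithm P, for **LSP** |
| IV-E | R | Rate-SINR conversion, for **WSRMP** |

### A. Conversion to a Symmetric Network

**Lemma 3.** *If $i\ne j$ and $\tau\ge\max\{d(i,j),\lambda_i\}$, then*

$$S_{ij}\ge\Big(\frac{\lambda_i\lambda_j}{6\tau\max\{\tau,\ell_j\}}\Big)^a\ge\Big(\frac{\lambda_i\min\{\lambda_j,\tau\}}{6\tau^2}\Big)^a. \tag{2}$$

*Proof.* One endpoint of $j$ is within $2\tau$ of both endpoints of $i$. The other is within $2\tau+\ell_j\le3\max\{\tau,\ell_j\}$ of both. This gives the first inequality, and $\ell_j\le\lambda_j$ gives the second. ∎

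Taking $\tau=10\lambda_i$ shows that if $\|S_F\|<600^{-a}$, then $F$ is *separated*:

$$d(i,j)>10\lambda_i\qquad\text{for all } i\prec j \text{ in } F. \tag{3}$$

Lemma 1 gives $\|S_F\|\le\rho(\Psi_F)$. For general gains there is no converse. In a metric there is one.

**Theorem 2.** *There is an absolute constant $c_0$ such that $\varepsilon=c_0^{-(1+\alpha)}$ satisfies $\varepsilon<\min\{1/4,600^{-a}\}$ and*

$$\|S_F\|\le\varepsilon\quad\Longrightarrow\quad\rho(\Psi_F)<1/4 .$$

The proof is in Appendix A. We fix this $\varepsilon$ from now on.

**Definition 2.** A set $F$ is *admissible* if $\|S_F\|\le1$, and *sparse* if $\|S_F\|\le\varepsilon$.

**Corollary 1.**

1. *Every feasible set is admissible.*
2. *Every admissible set can be partitioned into $\lceil8/\varepsilon\rceil$ sparse sets.*
3. *Every sparse set can be partitioned into at most two feasible sets. These sets and their powers can be found in polynomial time.*

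*Proof.* 1) We have $d^{-\alpha}\le d_0^{-\alpha}+1/P_T$. Together with (1) and the budget, this gives $\Psi_Fp\le p$. Apply Lemma 1.

2) Take $v>0$ with $S_Fv\le2v$. Apply Lemma 2 to $M_{ij}=S_{ij}v_j/v_i$ with $L=2$ and $k=\lceil8/\varepsilon\rceil$, and then apply Lemma 1.

3) Two links with $\lambda^\alpha>P_T/4$ have $S_{ij}>1/4$. A sparse set therefore contains at most one such link, which we serve alone. On the remaining set $F'$, Theorem 2 and Lemma 1 give $p>0$ with $\Psi_{F'}p\le p/4$. The interference term in (1) is then at most $p_i/4$.

If $P_T=\infty$, a large multiple of $p$ satisfies (1). Otherwise scale $p$ to have sum $P_T$. Since $\Psi_{ij}\ge\lambda_i^\alpha/P_T$ for $j\ne i$,

$$\lambda_i^\alpha=\frac{\lambda_i^\alpha}{P_T}\Big(p_i+\sum_{j\ne i}p_j\Big)\le\frac{p_i}4+(\Psi_{F'}p)_i\le\frac{p_i}2 .$$

So (1) holds. ∎

### B. Coupling between Link Sets

Define a matrix that ignores distances below the reach of the links:

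$$K_{ij}=\frac{(\lambda_i\lambda_j)^a}{\max\{\lambda_i,\lambda_j,d(s_i,s_j)\}^{\alpha}} .$$

It has unit diagonal. Take $\tau$ in (2) to be the maximum in the denominator. This gives $K_{ij}\le6^aS_{ij}$ for $i\ne j$, and so

$$\|K_F\|\le1+6^a\qquad\text{for admissible } F. \tag{4}$$

On nonnegative vectors, $K$ behaves like a positive semidefinite matrix.

**Lemma 4.** *For all $f,g\ge0$, we have $f^TKg\le2^\alpha(f^TKf)^{1/2}(g^TKg)^{1/2}$.*

The proof is in Appendix B.

**Definition 3.** Let $F$ be sparse and let $i$ be any link. The *guard* $\pi_F(i)$ is the first link $j\in F$, in the order $\prec$, with $i\prec j$ and $d(i,j)\le\lambda_j$. If there is none, $i$ has no guard in $F$.

**Theorem 3.** *Let $F$ be sparse. For every $f\ge0$, and every $g\ge0$ supported on $F$,*

$$\sum_i\ \sum_{j\in F:\ i\prec j,\ j\ne\pi_F(i)}f_iS_{ij}g_j\le C\,(f^TKf)^{1/2}\|g\|. \tag{5}$$

*Proof.* Consider a pair $(i,j)$ in the sum.

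Suppose $d(i,j)>\lambda_j$. Then $d(s_i,s_j)\le d(i,j)+2\lambda_j\le3d(i,j)$. Both $d(s_j,r_i)$ and $d(s_i,r_j)$ are at least $d(i,j)$, so $S_{ij}\le3^\alpha K_{ij}$.

Suppose $d(i,j)\le\lambda_j$. Then $k=\pi_F(i)$ exists and $i\prec k\prec j$. Each endpoint of $i$ is within $3\lambda_k$ of each endpoint of $k$, while $d(k,j)>10\lambda_k$ by (3). Hence $d(s_j,r_i)\ge d(s_j,r_k)/2$ and $d(s_i,r_j)\ge d(s_k,r_j)/2$. Also $K_{ik}\ge3^{-\alpha}(\lambda_i/\lambda_k)^a$. Therefore

$$S_{ij}\le2^\alpha(\lambda_i/\lambda_k)^aS_{kj}\le6^\alpha K_{ik}S_{kj}.$$

The left side of (5) is thus at most $6^\alpha f^TKg'$, where $g'=(I+S_F)g$ is supported on $F$ and $\|g'\|\le2\|g\|$. Apply Lemma 4 and (4). ∎

### C. Algorithm for MWSP

Put $u_i=\sqrt{w_i}$. For $i\prec j$, define the penalty

$$\phi_{ij}=\phi_{ji}=\min\{w_i,\ u_iu_jS_{ij}/\varepsilon\}.$$

The first option gives up the link of smaller reach. The second pays for the interference in both directions. Scanning by increasing reach follows [7], [8], and selecting first and pruning afterwards is familiar from local-ratio algorithms [17].

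> **Algorithm W** (Solving **MWSP**).
> 1. Start with $A=\emptyset$ and scan the links in the order $\prec$. Add $j$ to $A$ if $\sum_{i\in A}(\phi_{ij}+u_iu_jK_{ij})\le w_j/2$.
> 2. Set $A'=A$. While some $k\in A'$ has $\sum_{j\in A'\setminus\{k\}}\phi_{kj}\ge w_k$, delete $k$ from $A'$.
> 3. Split $A'$ by Corollary 1 and output the heavier part.

**Theorem 4.** *Algorithm W outputs a feasible set whose weight is at least $w(F)/C$ for every admissible set $F$.*

*Proof.* Step 1 ensures that

$$\sum_{i,j\in A,\ i\prec j}(\phi_{ij}+u_iu_jK_{ij})\le w(A)/2. \tag{6}$$

Let $f$ equal $u$ on $A$ and zero elsewhere. Then (6) gives $f^TKf\le2w(A)$.

Let $F$ be sparse. Every $j\in F\setminus A$ was rejected, so

$$\frac{w(F\setminus A)}2\le\sum_{i\in A}\ \sum_{j\in F,\ i\prec j}(\phi_{ij}+u_iu_jK_{ij}).$$

For pairs with $j=\pi_F(i)$, use $\phi_{ij}\le w_i$. These penalties add up to at most $w(A)$. Bound the other penalties by Theorem 3, with $g$ equal to $u$ on $F$. Bound the terms containing $K$ by Lemma 4 and (4). We obtain

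$$w(F)\le3w(A)+C\sqrt{w(A)\,w(F)},$$

and hence $w(F)\le Cw(A)$. By Corollary 1, this extends to admissible $F$ with a larger $C$.

A deletion in Step 2 does not decrease $w(A')-\sum_{i\prec j\text{ in }A'}\phi_{ij}$. By (6), the final set has $w(A')\ge w(A)/2$.

At termination, every pair $i\prec j$ in $A'$ has $\phi_{ij}<w_i$, so $\phi_{ij}=u_iu_jS_{ij}/\varepsilon$. The stopping condition then reads $\sum_{j\in A'}S_{kj}u_j<\varepsilon u_k$ for all $k\in A'$. By Lemma 1, $A'$ is sparse. Step 3 loses at most a factor two. ∎

### D. Algorithm for LSP

Each pair of links is handled in one of two ways. It can be declared a conflict, at unit cost to the link of smaller reach. Otherwise its coupling is charged to both links, in amounts whose product is $S_{ij}^2$. A linear program makes this choice.

Let $m=\lceil\log_2(2\sqrt n)\rceil$. For $i\prec j$, introduce variables $z_{ij}\ge0$ and $y_{ijt}\ge0$, for integers $|t|\le m$. Set $y_{ijt}=0$ if $S_{ij}=\infty$, with $\infty\cdot0=0$. Define a matrix $M$ with zero diagonal by

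$$M_{ij}=z_{ij}+S_{ij}\sum_t2^ty_{ijt},\qquad M_{ji}=S_{ij}\sum_t2^{-t}y_{ijt}\qquad(i\prec j).$$

The program is

$$\min L\quad\text{s.t.}\quad L\ge1,\qquad z_{ij}+\sum_ty_{ijt}=1\ \ (i\prec j),\qquad\sum_jM_{ij}\le L\ \ (\text{all } i). \tag{7}$$

> **Algorithm L** (Solving **LSP**).
> 1. Solve (7) for $L$ and $M$.
> 2. Run Algorithm P on $M$ with $k=\lceil8L/\varepsilon\rceil$.
> 3. Split each class by Corollary 1.

**Theorem 5.** *If the optimum of **LSP** is $T$, Algorithm L outputs a feasible schedule with at most $CT$ slots.*

*Proof.* We first show that $L\le CT$. By Corollary 1, the links have a partition into sparse sets $F_1,\dots,F_{T'}$ with $T'\le CT$. Call a pair $i\prec j$ *guarded* if $j$ is the guard of $i$ in the set containing $j$. Each link is the first member of at most $T'$ guarded pairs.

Let $B$ be the symmetric matrix obtained from $S$ by setting the guarded entries to zero. For $f\ge0$, let $f_b$ be its restriction to $F_b$. Theorem 3 and (4) give

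$$f^TBf\le C\sum_{b,b'}\|f_b\|\,\|f_{b'}\|\le CT'\|f\|^2 .$$

Since $B$ is nonnegative, $\|B\|\le L_0:=CT'$.

The vector $v=(I-B/(2L_0))^{-1}\mathbf 1$ satisfies $Bv\le2L_0v$, $v\ge\mathbf 1$ and $\|v\|\le2\sqrt n$. Round its entries down to powers of two. The rounded vector $\bar v$ satisfies $B\bar v\le4L_0\bar v$, and its entries lie in $[1,2\sqrt n]$.

For guarded pairs, set $z_{ij}=1$. For the other pairs, set $y_{ijt}=1$ at the $t$ with $2^t=\bar v_j/\bar v_i$. The row sums of the resulting matrix are at most $T'+4L_0$. This proves $L\le CT$. In particular $k\le Cn$, so Step 2 takes polynomial time.

Now let $F$ be a class produced in Step 2. By Lemma 2, the row sums of $M_F$ are at most $\varepsilon/2$. Thus $z_{ij}\le1/2$ for each pair $i\prec j$ in $F$, and the Cauchy–Schwarz inequality gives

$$M_{ij}M_{ji}\ge S_{ij}^2\Big(\sum_ty_{ijt}\Big)^2\ge S_{ij}^2/4 .$$

By Lemma 1, $\|S_F\|\le2\rho(M_F)\le\varepsilon$. Every class is therefore sparse, and Step 3 produces at most $2k\le CT$ feasible slots. ∎

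### E. Rate-SINR Conversion for WSRMP

As in [1], we solve the rate problem through an SINR problem. Logarithms here are natural.

> **Algorithm R** (Solving **WSRMP**).
> 1. For each link $i$ and each integer $t\ge0$ with $2^t\ell_i^\alpha\le P_T$, create a copy of $i$ with target $2^t$ and weight $w_i\log(1+2^t)$.
> 2. Run Algorithm W on the copies.
> 3. Output the better of this solution and the best single link at power $P_T$.

**Theorem 6.** *Algorithm R achieves at least $1/C$ of the optimum of **WSRMP**.*

*Proof.* The number of copies is polynomial in the input length. Two copies of one link have $S_{ij}\ge1$, so Step 2 selects at most one copy of each link. Its weighted sum-rate is at least the weight of the selected set.

Let $p^*$ be optimal, with SINRs $\gamma_i^*$. Divide the links with $\gamma_i^*>0$ into three groups.

*Links with $\gamma_i^*\ge1$.* Round each SINR down to a power of two. The corresponding copies form a feasible set, which keeps at least half of this group's contribution.

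*Links with $\ell_i^\alpha>P_T$.* They contribute at most $\sum_iw_ip_i^*\ell_i^{-\alpha}\le\max_iw_iP_T\ell_i^{-\alpha}$, with the sum and maximum taken over the group. Since $\log(1+x)\ge x\log2$ on $[0,1]$, the best single link achieves at least $\log2$ times this amount.

*The remaining links.* Take their copies with target one, and put $\tilde p_i=p_i^*/\gamma_i^*$. The definition of the SINR, the budget, and $d^{-\alpha}\le d_0^{-\alpha}+1/P_T$ give

$$\sum_j\Psi_{ij}\gamma_j^*\tilde p_j\le\tilde p_i .$$

Sample each link $j$ independently with probability $\gamma_j^*/2$. Keep a sampled link $i$ if $\sum_{j\text{ sampled}}\Psi_{ij}\tilde p_j\le\tilde p_i$. By Markov's inequality, a sampled link is kept with probability at least $1/2$. The kept set is admissible by Lemma 1. Its expected weight is at least $\frac{\log2}4\sum_iw_i\gamma_i^*$, which is at least $\frac{\log 2}{4}$ times the contribution of the group.

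One of the groups contributes at least a third of the optimum. If it is the second, Step 3 gives the result. Otherwise Theorem 4 does. ∎

**Remark 1.** When $\alpha$ is part of the input, exponential dependence on it cannot be avoided. Given a graph on $n$ vertices, put $d_0(s_j,r_i)=1$ if $i=j$ or if $i$ and $j$ are adjacent. Let all other distinct points be at distance two. With unit targets, $P_T=\infty$ and $\alpha=\lceil\log_2n\rceil+1$, the feasible sets are exactly the independent sets. For every $\delta>0$, approximating the chromatic number or the independence number within $n^{1-\delta}$ is NP-hard [18]. So a ratio of $2^{o(\alpha)}$ for **LSP** or **MWSP** would imply P = NP.

## V. Conclusion

With power control, link scheduling, weighted link selection and weighted sum-rate maximization all have constant-factor approximations in every metric space. Duality reduces feasibility to the norm of a symmetric matrix, and reverse powers provide the prices that round a linear program to a schedule.

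The constants are large and have not been optimized. The results cover unlimited power and a total budget per slot. They do not cover individual power limits or scheduling with prescribed powers.

## Appendix

### A. Proof of Theorem 2

Let $F$ be separated. All links below belong to $F$, and $O(1)$ denotes a term bounded by an absolute constant. We construct positive numbers $p_i$ such that $\tilde\Psi_{ik}=\Psi_{ik}p_k/p_i$ satisfies

$$\tilde\Psi\le\sum_{m\ge1}(C_0S_F)^m\quad\text{entrywise}, \tag{8}$$

where $C_0\le c^{1+\alpha}$ for an absolute constant $c$. If $C_0\|S_F\|<1/5$, then (8) gives $\rho(\Psi_F)=\rho(\tilde\Psi)<1/4$. This proves the theorem for large enough $c_0$.

**Step 1: A potential that records the direction of the links.** For a point $x$ and a scale $t>0$, put

$$h_j(x,t)=\log\frac{\min\{\lambda_j,\max\{d(x,r_j),t\}\}}{\min\{\lambda_j,\max\{d(x,s_j),t\}\}},\qquad h(x,t)=\sum_jh_j(x,t).$$

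Let $I_j(x)$ be the interval $(d(x,j),\lambda_j)$, which may be empty. If $j\prec j'$ and $I_j(x)$ is nonempty, then (3) gives

$$d(x,j')>9\lambda_j. \tag{9}$$

For fixed $x$, the nonempty intervals are therefore disjoint and ordered as their links are. We need two properties of $h$.

*(H1) As a function of $\log t$, the term $h_j(x,t)$ is continuous and piecewise linear. Its slope lies in $[-1,1]$ on $I_j(x)$ and is zero elsewhere.*

Indeed, the slope is $\mathbf 1\{d(x,r_j)<t<\lambda_j\}-\mathbf 1\{d(x,s_j)<t<\lambda_j\}$.

*(H2) If $d(x,y)\le t$, then $|h(x,t)-h(y,t)|\le3$.*

To see this, put $\delta_j=\min\{d(x,j),d(y,j)\}$. Link $j$ contributes to the difference only if $\max\{\delta_j,t\}<\lambda_j$. Its contribution is then at most $2t/\max\{\delta_j,t\}$ in absolute value. If $j\prec j'$ both contribute, (3) gives

$$\delta_{j'}>10\lambda_j-\delta_j-t>8\max\{\delta_j,t\}.$$

The total is therefore at most $2(1+\frac18+\frac1{64}+\cdots)<3$.

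**Step 2: The powers.** Set $p_i=\lambda_i^a\exp(a\,h(s_i,\lambda_i))$, and fix $i\prec k$. Direct substitution gives $\tilde\Psi_{ik}=S_{ik}e^{aD}$ and $\tilde\Psi_{ki}=S_{ik}e^{-aD}$, where

$$D=\log\frac{d(s_i,r_k)}{d(s_k,r_i)}+h(s_k,\lambda_k)-h(s_i,\lambda_i).$$

Let $t=d(i,k)=d(x,y)$, where $x$ is an endpoint of $i$ and $y$ is an endpoint of $k$. By (3), $t>10\lambda_i$. For any endpoint $x'$ of $i$ and any endpoint $y'$ of $k$, the triangle inequality shows that $d(x',y')$ is within a factor three of $\max\{t,d(y,y')\}$. Hence

$$S_{ik}\le\Big(\frac{9\lambda_i\lambda_k}{t\max\{t,\ell_k\}}\Big)^a,\qquad\log\frac{d(s_i,r_k)}{d(s_k,r_i)}=h_k(y,t)+O(1). \tag{10}$$

For the second relation, note that if $t\le\lambda_k$, the minima with $\lambda_k$ in $h_k(y,t)$ have no effect. If $t>\lambda_k$, both maxima $\max\{t,d(y,y')\}$ equal $t$, and $h_k(y,t)=0$.

Let $U$ be the measure, with respect to $d\tau/\tau$, of the part of $(\lambda_i,t)$ covered by the intervals $I_j(x)$. Define $U'$ in the same way from $(\lambda_k,t)$ and the intervals $I_j(y)$, with $U'=0$ if $t\le\lambda_k$. By (H1) and (H2),

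$$|h(s_i,\lambda_i)-h(y,t)|\le U+O(1),\qquad h(s_k,\lambda_k)=h(y,\lambda_k)+O(1).$$

If $t\le\lambda_k$, then $(t,\lambda_k)\subset I_k(y)$ meets no other interval $I_j(y)$. So $h(y,t)-h(y,\lambda_k)=h_k(y,t)$. If $t>\lambda_k$, then $h_k(y,t)=0$ and $|h(y,t)-h(y,\lambda_k)|\le U'$. In both cases $|D|\le U+U'+O(1)$, and so

$$\max\{\tilde\Psi_{ik},\tilde\Psi_{ki}\}\le C\,S_{ik}\,e^{a(U+U')}. \tag{11}$$

**Step 3: Comparison with a walk.** Let $j_1\prec\dots\prec j_\mu$ be the links whose intervals $I_j(x)$ meet $(\lambda_i,t)$. Put $j_0=i$ and $\delta_\nu=d(x,j_\nu)$. For $1\le\nu\le\mu$, (9) gives

$$9\lambda_{j_{\nu-1}}<\delta_\nu<\min\{\lambda_{j_\nu},t\}.$$

Write $j=j_\mu$, allowing $\mu=0$. By the definition of $U$,

$$\lambda_ie^{U}=\min\{\lambda_j,t\}\prod_{\nu=1}^{\mu}\frac{\lambda_{j_{\nu-1}}}{\delta_\nu}.$$

We have $d(j_{\nu-1},j_\nu)\le2\delta_\nu$. Lemma 3 with $\tau=2\delta_\nu$ therefore gives $(\lambda_{j_{\nu-1}}/\delta_\nu)^a\le24^aS_{j_{\nu-1}j_\nu}$. Thus

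$$(\lambda_ie^U)^a\le\min\{\lambda_j,t\}^a\,\Pi,\qquad\Pi=\prod_{\nu=1}^\mu24^aS_{j_{\nu-1}j_\nu}. \tag{12}$$

Also $d(x,j)<t$, so $j\ne k$.

*Case $t\le\lambda_k$.* Here $d(j,k)<2t$, so (3) forces $j\prec k$ and $\lambda_j<t$. Lemma 3 with $\tau=2t$ gives

$$\Big(\frac{\lambda_j\lambda_k}{t\max\{t,\ell_k\}}\Big)^a\le24^aS_{jk}.$$

By (10) and (12), the right side of (11) is at most $C\,\Pi\,S_{jk}$.

*Case $t>\lambda_k$.* Apply the construction leading to (12) at $y$ as well. It gives a walk from $k$ to a link $j'$ with $d(y,j')<t$, and a corresponding product $\Pi'$. The right side of (11) is at most

$$C\,\Pi\,\Pi'\Big(\frac{\min\{\lambda_j,t\}\min\{\lambda_{j'},t\}}{t^2}\Big)^a .$$

If $j=j'$, the last factor is at most one. Otherwise $d(j,j')<3t$, so by (3) the earlier of the two links has reach below $t$. Lemma 3 with $\tau=3t$ then bounds the last factor by $54^aS_{jj'}$.

In each case we have a walk from $i$ to $k$ with some number $m$ of steps, and $m\ge1$ because $i\ne k$. Both $\tilde\Psi_{ik}$ and $\tilde\Psi_{ki}$ are at most $C\cdot24^{am}$ times the product of the entries of $S$ along this walk. That product is at most $(S_F^m)_{ik}$, and $S_F$ is symmetric. This proves (8). ∎

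### B. Proof of Lemma 4

For finitely supported measures $\mu,\nu$, let

$$E(\mu,\nu;t)=(\mu\times\nu)\{(x,y):d(x,y)\le t\}.$$

Let $B(x,t)$ denote a closed ball. Suppose $x$ is in the support of $\mu$, $y$ is in the support of $\nu$, and $d(x,y)\le t$. Then $B(y,t)\subset B(x,2t)$ and $B(x,t)\subset B(y,2t)$, so

$$1\le\Big(\frac{\mu(B(x,2t))}{\nu(B(x,t))}\Big)^{1/2}\Big(\frac{\nu(B(y,2t))}{\mu(B(y,t))}\Big)^{1/2}.$$

Both denominators are positive. Integrate over all such pairs and apply the Cauchy–Schwarz inequality. In the first factor, integration over $y$ cancels the denominator, and in the second, integration over $x$ does. Hence

$$E(\mu,\nu;t)\le E(\mu,\mu;2t)^{1/2}E(\nu,\nu;2t)^{1/2}. \tag{13}$$

Let $\mu_t$ place mass $\lambda_i^af_i$ at $s_i$ for each link with $\lambda_i\le t$. Define $\nu_t$ from $g$ in the same way. Since $\tau^{-\alpha}=\alpha\int_\tau^\infty t^{-\alpha-1}dt$,

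$$f^TKg=\alpha\int_0^\infty E(\mu_t,\nu_t;t)\,t^{-\alpha-1}\,dt .$$

Apply (13), use $\mu_t\le\mu_{2t}$ and $\nu_t\le\nu_{2t}$, and apply the Cauchy–Schwarz inequality in $t$. The substitution $t'=2t$ turns the two resulting integrals into $2^\alpha f^TKf$ and $2^\alpha g^TKg$. ∎

## References

[1] A. Liu, Y. Liu, H. Xiang and W. Luo, "Technical report: MIMO B-MAC interference network optimization under rate constraints by polite water-filling and duality," arXiv:1006.5445, 2010.

[2] P. Gupta and P. R. Kumar, "The capacity of wireless networks," *IEEE Trans. Inf. Theory*, 2000.

[3] T. Moscibroda and R. Wattenhofer, "The complexity of connectivity in wireless networks," *INFOCOM*, 2006.

[4] M. Andrews and M. Dinitz, "Maximizing capacity in arbitrary wireless networks in the SINR model: Complexity and game theory," *INFOCOM*, 2009.

[5] Z.-Q. Luo and S. Zhang, "Dynamic spectrum management: Complexity and duality," *IEEE J. Sel. Topics Signal Process.*, 2008.

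[6] M. M. Halldórsson, "Wireless scheduling with power control," *ACM Trans. Algorithms*, 2012.

[7] T. Kesselheim, "A constant-factor approximation for wireless capacity maximization with power control in the SINR model," *SODA*, 2011.

[8] T. Kesselheim, "Approximation algorithms for wireless link scheduling with flexible data rates," *ESA*, 2012.

[9] M. M. Halldórsson and T. Tonoyan, "How well can graphs represent wireless interference?" *STOC*, 2015.

[10] E. I. Ásgeirsson, M. M. Halldórsson and T. Tonoyan, "Universal framework for wireless scheduling problems," *ICALP*, 2017.

[11] M. M. Halldórsson and R. Wattenhofer, "Wireless network algorithmics," in *Computing and Software Science*, LNCS 10000, 2019.

[12] J. Zander and M. Frodigh, "Comment on 'Performance of optimum transmitter power control in cellular radio systems'," *IEEE Trans. Veh. Technol.*, 1994.

[13] M. Schubert and H. Boche, "Solution of the multiuser downlink beamforming problem with individual SINR constraints," *IEEE Trans. Veh. Technol.*, 2004.

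[14] A. J. Schwenk, "Tight bounds on the spectral radius of asymmetric nonnegative matrices," *Linear Algebra Appl.*, 1986.

[15] N. Alon, "Splitting digraphs," *Combin. Probab. Comput.*, 2006.

[16] J. Bang-Jensen and M. M. Halldórsson, "Vertex coloring edge-weighted digraphs," *Inf. Process. Lett.*, 2015.

[17] Y. Ye and A. Borodin, "Elimination graphs," *ACM Trans. Algorithms*, 2012.

[18] D. Zuckerman, "Linear degree extractors and the inapproximability of Max Clique and Chromatic Number," *Theory of Computing*, 2007.
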